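\documentclass[10pt]{amsart}

\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lev}{lev}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}

\title{A Sharp Rank--Norm Law for Projections on Finite-Dimensional Normed Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K(n,L)$ be the largest $k$ such that every $n$-dimensional real normed space has a
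projection of norm at most $L$ whose rank and corank are at least $k$. For large $n$ and
$C\log n\le L\le\sqrt n$ we prove
$$
\exp\left(c\sqrt{\log n\,\log L}\right)\le K(n,L)\le\exp\left(C\sqrt{\log n\,\log L}\right).
$$
The previous upper bound was of order $L\sqrt{n\log n}$. It follows that, for each fixed
$0<\alpha<1$, there are $n$-dimensional spaces on which all projections of rank and corank at
least $n^\alpha$ have norm at least $n^{c\alpha^2}$, and that the order $\alpha^2$ is optimal.
Thus the generalized Auerbach systems asked for by Szarek and Tomczak-Jaegermann need not
exist, even if their constant may grow like a small power of $n$. The examples are explicit
renormings of $\ell_q^n$. They are analysed by quantizing coordinates into levels,
compressing every operator to a scalar, and applying a trace estimate to eigenspaces.
\end{abstract}

\maketitle

\section{Introduction}

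For a projection $P$ on a finite-dimensional real normed space, write
$$
\rho(P)=\min\{\rank P,\ \rank(I-P)\}.
$$
The quantitative form of the nontrivial projection problem is to find the growth of
$$
K(n,L)=\max\{k:\text{every $n$-dimensional space has a projection $P$ with }
\norm P\le L,\ \rho(P)\ge k\}.
$$
Geometrically, one asks how large the two factors can be made when an arbitrary symmetric
convex body is approximated, up to a factor of order $L$, by a direct product. The question
goes back to the ICM lectures of Pisier and Milman; see \cite{ST} for its history. By the
Kadec--Snobar theorem \cite{KS}, every $k$-dimensional subspace is the range of a projection
of norm at most $\sqrt k$, so only $L\le\sqrt n$ is of interest. The random spaces of Gluskin
\cite{Gluskin} and Szarek \cite{Szarek}, which solved the finite-dimensional basis problem,
give
$$
K(n,L)\le CL\sqrt{n\log n}.
$$
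In the other direction, Szarek and Tomczak-Jaegermann \cite{ST} proved
$$
K(n,C\log n)\ge c\exp\left(\tfrac12\sqrt{\log n}\right).
$$
They showed that this is nearly optimal if the range of the projection must be close to
$\ell_1^k$, $\ell_2^k$ or $\ell_\infty^k$. Their test spaces are the spaces $\ell_q^n$, which
have contractive projections of every rank and so give no upper bound on $K(n,L)$. They
pointed out that the known examples leave room for bounded projections of rank about
$\sqrt n$, and asked whether every space has a \emph{generalized Auerbach system}: for each
$\sqrt n<m\le n$, a decomposition into $m$ subspaces of approximately equal dimensions whose
coordinate projections are bounded by a universal constant. Recent work concerns other
aspects of the problem. The preprint \cite{OpenAI} proves the cotype--cotype conjecture, which
bears on a qualitative variant discussed in \cite{ST}, and Kobos \cite{Kobos} keeps
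projections of fixed corank uniformly away from norm one. We determine $\log K(n,L)$ up to
universal factors for all $L$ from the norm bound of \cite{ST} up to $\sqrt n$.

\begin{theorem}[The rank--norm law] \label{thm:main}
There are universal constants $c,C>0$ such that, for all sufficiently large $n$,
\begin{align} \label{eq:upper}
K(n,L)\le\exp\left(C\sqrt{\log n\,\log(L\log n)}\right)
\quad(1\le L\le\sqrt n),
\end{align}
and
\begin{align} \label{eq:main}
c\sqrt{\log n\,\log L}\le\log K(n,L)\le C\sqrt{\log n\,\log L}
\quad(C\log n\le L\le\sqrt n).
\end{align}
\end{theorem}

\begin{corollary}[Prescribed rank] \label{cor:rank}
Let $n$ be sufficiently large and let $k$ be an integer with
$\exp(C\sqrt{\log n\,\log\log n})\le k\le n/2$. There is an $n$-dimensional space on which
every projection with $\rho(P)\ge k$ satisfies
$$
\norm P\ge\exp\left(c\,\frac{\log^2k}{\log n}\right).
$$
Conversely, every $n$-dimensional space has a projection with $\rho(P)\ge k$ and
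$\norm P\le\exp(C\log^2k/\log n)$.
\end{corollary}

Take $k=\lceil n^{1/4}\rceil$. In the resulting space, a decomposition into
$m=\lceil n^{2/3}\rceil$ subspaces of comparable dimensions has all its coordinate projections
of norm at least $n^{c/16}$. The question on generalized Auerbach systems therefore has a
negative answer, by a power of $n$. For $L<C\log n$ we prove only the upper bound
\eqref{eq:upper}; in particular, the theorem does not decide whether $K(n,L)\to\infty$ for a
fixed $L$.

Logarithms are natural unless a base is shown. The letters $c,C,C_0,C_1,\ldots$ stand for
universal positive constants, which we do not try to optimize.

The main part of the theorem is the upper bound. Its last step draws on Friedland's lower
bound for the distance to the cross-polytope \cite{Friedland}. There an arbitrary inscribed
basis is handled by an exact quantization with a uniformly small remainder, by a compression
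which holds for all quantized configurations at once, and by a trace identity which compares
the dimension of a subspace with the compressed sizes. We treat eigenspaces with
a similar remainder and trace identity. Our construction is a
deterministic one, since the known estimates for random spaces stop at rank $\sqrt n$.

Fix integers $q,\lambda\ge2$. We sort the coordinates of a vector by their magnitude in base
$\lambda$, modulo a fixed period, and renorm $\ell_q^n$ so that certain residues amplify the
eigenspaces of five fixed involutions by the factor $\lambda$. Normalized sums of disjointly
supported vectors can be moved to any residue. This forces every operator $T$ to nearly
commute with the involutions when it is tested on long disjoint families. Averaging over words
of length $O(\log n)$ then compresses $T$ to a scalar on all such families. Finally, a trace
identity finds an almost disjoint family in each large subspace. For an eigenvalue $\mu$ of $T$
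we obtain
$$
\dim\ker(T-\mu I)\ge\lambda^{Cq}n^{2/q}
\quad\Longrightarrow\quad
\abs{\mu-\frac{\tr T}n}\le C\,\frac{\log n}\lambda\,\norm T.
$$
Applying this to the eigenvalues $0$ and $1$ of a projection, with
$$
\lambda\asymp L\log n,
\quad
q\asymp\sqrt{\frac{\log n}{\log\lambda}},
$$
gives \eqref{eq:upper}.

Several ingredients have older relatives. Renorming by nearly biorthogonal classes of vectors
and functionals is an idea of Gowers and Maurey \cite{GM}, and norms which oscillate with the
size of the coordinates occur in the Orlicz spaces of Lindenstrauss and Tzafriri
\cite[Chapter 4]{LT}. Copies of $\ell_q^m$ in large subspaces of $\ell_q^n$ were found by
Figiel and Johnson \cite{FJ} for $q=\infty$ and by Bourgain and Tzafriri \cite{BT} for
$2<q<\infty$. A balance between $q$ and $n$ like ours appears in \cite{ST}. The lower bound
in \eqref{eq:main} is obtained from the dichotomy of \cite{ST} by stopping its blocking
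procedure earlier.

\section{Exact quantization and the norm} \label{sec:norm}

Until Proposition~\ref{prop:space}, $n\ge3$ is odd, coordinates are indexed by $\Z_n$, and
$q,\lambda\ge2$ are integers. Put
$$
p=\frac q{q-1},
\quad
M=4^{12}.
$$
The \emph{level} of a number $t>0$ is the integer $\lev(t)=j$ for which
$\lambda^{-j-1}<t\le\lambda^{-j}$. For $s,r\in\Z_M$, set
\begin{align*}
\cA_s&=\{x\in B_q^n:\lev(|x(\omega)|)\equiv s \pmod M\text{ whenever }x(\omega)\ne0\},\\
\cF_r&=\{f\in B_p^n:\lev(|f(\omega)|^{p-1})\equiv r \pmod M\text{ whenever }f(\omega)\ne0\}.
\end{align*}
These sets are invariant under signed permutations of the coordinates. A family of vectors is
called \emph{disjoint} if their supports are pairwise disjoint. Distances in $\Z_M$ are
cyclic.

\begin{lemma}[Quantization by levels] \label{lem:levels}
The following statements hold.
\begin{enumerate}
\item[(i)] Each $x\in B_q^n$ is a sum $\sum_{s\in\Z_M}x_s$ of coordinate restrictions
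$x_s\in\cA_s$. Each $f\in B_p^n$ is likewise a sum of restrictions $f_r\in\cF_r$.
\item[(ii)] Let $j\ge0$ be an integer and $t=\lambda^{jq}$. If $x_1,\ldots,x_t\in\cA_s$ and
$f_1,\ldots,f_t\in\cF_r$ are two disjoint families, then, for all signs $\varepsilon_i$,
$$
t^{-1/q}\sum_{i=1}^t\varepsilon_ix_i\in\cA_{s+j},
\quad
t^{-1/p}\sum_{i=1}^t\varepsilon_if_i\in\cF_{r+j}.
$$
\item[(iii)] If $s$ and $r$ are at distance at least $2$, then
$\abs{\langle x,f\rangle}\le2/\lambda$ for all $x\in\cA_s$ and $f\in\cF_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), group the nonzero coordinates by the residue of their level. In (ii), disjointness
puts the two sums in $B_q^n$ and $B_p^n$. Since $t^{-1/q}=(t^{-1/p})^{p-1}=\lambda^{-j}$,
each of the relevant levels increases by exactly $j$.

For (iii), consider a coordinate at which $u=|x(\omega)|$ and $v=|f(\omega)|^{p-1}$ are both
nonzero. Their levels differ by at least $2$, so $u\le v/\lambda$ or $v\le u/\lambda$. In
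either case
$$
|x(\omega)f(\omega)|=uv^{q-1}\le\frac{u^q+v^q}\lambda
=\frac{|x(\omega)|^q+|f(\omega)|^p}\lambda.
$$
Now sum over $\omega$.
\end{proof}

For $1\le a\le10$, let
$$
R_a=\{4^a,-4^a\}\subset\Z_M.
$$
A residue is \emph{$a$-free} if it is at distance at least $2$ from every element of
$\bigcup_{b\ne a}R_b$.

\begin{lemma}[Alignment of residues] \label{lem:align}
For every $1\le a\le10$ and all $s,r\in\Z_M$, there is $0\le j<M$ such that $r+j\in R_a$ and
$s+j$ is $a$-free.
\end{lemma}

\begin{proof}
The first condition holds for the two shifts $j_\pm\equiv\pm4^a-r$. Suppose the second fails
for both. Then
$$
s+j_+\equiv u+e,
\quad
s+j_-\equiv v+e',
$$
where $u=\pm4^b$, $v=\pm4^{b'}$, $b,b'\ne a$, and $|e|,|e'|\le1$. The integer
$N=2\cdot4^a-u+v$ is congruent to $e-e'$ modulo $M$, and $|N|\le4^{11}$. Thus $N=e-e'$. As
$N$ is divisible by $4$, it vanishes, so $u-v=2\cdot4^a$. If $b=b'$, then
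$u-v\in\{0,\pm2\cdot4^b\}$, which is impossible. If $b\ne b'$, the exponent of $2$ in $u-v$ is
even, whereas in $2\cdot4^a$ it is odd.
\end{proof}

Define three signed permutations by
$$
Se_\omega=e_{\omega+1},
\quad
De_\omega=e_{2\omega},
\quad
Ze_\omega=(-1)^{\lfloor2\omega/n\rfloor}e_\omega
\quad(0\le\omega<n).
$$
Every permutation is a product of two involutions, because on each of its cycles a rotation is
a product of two reflections. Fix permutation matrices $U_1,\ldots,U_4$ with $U_i^2=I$,
$S=U_1U_2$ and $D=U_3U_4$, and put $U_5=Z$. This gives ten projections
$$
\Pi_i=\frac{I+U_i}2,
\quad
\Pi_{i+5}=\frac{I-U_i}2
\quad(1\le i\le5).
$$
Both $\Pi_a$ and $I-\Pi_a$ are averages of two signed permutations, hence contractions on
$\ell_q^n$. Let $X=X(n,q,\lambda)$ be $\R^n$ with the norm
\begin{align} \label{eq:norm}
\norm x_X=\max\left\{\norm x_q,\
\lambda\max_{1\le a\le10}\ \max_{r\in R_a}\ \sup_{f\in\cF_r}\abs{\langle\Pi_ax,f\rangle}\right\}.
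\end{align}
By H\"older's inequality,
\begin{align} \label{eq:equiv}
\norm x_q\le\norm x_X\le\lambda\norm x_q.
\end{align}
For an operator $T$, the symbol $\norm T$ denotes its norm on $X$.

\begin{lemma}[Off-diagonal blocks] \label{lem:block}
Let $r\in R_a$ and let $s$ be $a$-free. For every operator $T$, every $x\in\cA_s$ and every
$f\in\cF_r$,
$$
\abs{\langle\Pi_aT(I-\Pi_a)x,f\rangle}\le\frac2\lambda\norm T.
$$
\end{lemma}

\begin{proof}
Let $y=(I-\Pi_a)x$. Then $\norm y_q\le1$ and $\Pi_ay=0$. For $b\ne a$, the vector $\Pi_by$ is
an average of four elements of $\cA_s$. Since $s$ is $a$-free, Lemma~\ref{lem:levels}(iii)
gives
$$
\lambda\abs{\langle\Pi_by,f'\rangle}\le2
\quad(r'\in R_b,\ f'\in\cF_{r'}).
$$
Hence $\norm y_X\le2$. Applying \eqref{eq:norm} to $Ty$, we get
$\lambda\abs{\langle\Pi_aTy,f\rangle}\le\norm{Ty}_X\le2\norm T$.
\end{proof}

\section{Simultaneous compression to scalars} \label{sec:compression}

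Put $m=\lambda^{Mq}$. For an operator $A$ on $\R^n$, define
$$
\sigma(A)=\sup\frac1m\abs{\sum_{i=1}^m\langle Ax_i,f_i\rangle},
$$
where the supremum runs over all disjoint families $x_1,\ldots,x_m\in B_q^n$ and all disjoint
families $f_1,\ldots,f_m\in B_p^n$. No relation between the two families is required. This is
a seminorm, and
\begin{align} \label{eq:invariance}
\sigma(WAW^{-1})=\sigma(A)
\end{align}
for every signed permutation $W$.

\begin{lemma}[Almost commutation] \label{lem:commute}
If $W$ is a product of at most $N$ factors from $\{U_1,\ldots,U_5\}$, then every operator $T$
satisfies
\begin{align} \label{eq:commute}
\sigma(WTW^{-1}-T)\le\frac{8M^2N}\lambda\norm T.
\end{align}
\end{lemma}

\begin{proof}
Fix $a$ and let $A=\Pi_aT(I-\Pi_a)$. Take families $(x_i)$ and $(f_i)$ as in the definition
of $\sigma$, and decompose them by Lemma~\ref{lem:levels}(i):
$$
x_i=\sum_{s\in\Z_M}x_{i,s},
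\quad
f_i=\sum_{r\in\Z_M}f_{i,r}.
$$
Fix $s$ and $r$, choose $j$ by Lemma~\ref{lem:align}, and put $t=\lambda^{jq}$. Since $t$
divides $m$, we may partition $\{1,\ldots,m\}$ into sets of size $t$. For one such set $J$ and
independent random signs $\varepsilon_i$, let
$$
x=t^{-1/q}\sum_{i\in J}\varepsilon_ix_{i,s},
\quad
f=t^{-1/p}\sum_{i\in J}\varepsilon_if_{i,r}.
$$
By Lemma~\ref{lem:levels}(ii), $x\in\cA_{s+j}$ and $f\in\cF_{r+j}$. Lemma~\ref{lem:block}
therefore applies to every choice of signs, and
$$
\frac1t\abs{\sum_{i\in J}\langle Ax_{i,s},f_{i,r}\rangle}
=\abs{\E\langle Ax,f\rangle}\le\frac2\lambda\norm T.
$$
Averaging over the sets $J$ and summing over the $M^2$ pairs $(s,r)$ gives
$$
\sigma(\Pi_aT(I-\Pi_a))\le\frac{2M^2}\lambda\norm T.
$$

Since $U_i=\Pi_i-\Pi_{i+5}$ and $\Pi_i+\Pi_{i+5}=I$,
$$
T-U_iTU_i=2\Pi_iT(I-\Pi_i)+2\Pi_{i+5}T(I-\Pi_{i+5}).
$$
This proves \eqref{eq:commute} for $N=1$. If $W=U_iV$, then
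$$
WTW^{-1}-T=U_i(VTV^{-1}-T)U_i+(U_iTU_i-T),
$$
and the general case follows by induction from \eqref{eq:invariance}.
\end{proof}

\begin{proposition}[Compression to a scalar] \label{prop:scalar}
Let $d=\lceil\log_2n\rceil$. For every operator $T$, with $\tau=n^{-1}\tr T$,
\begin{align} \label{eq:scalar}
\sigma(T-\tau I)\le\frac{96M^2d}\lambda\norm T.
\end{align}
\end{proposition}

\begin{proof}
The operator $Z_j=D^{-j}ZD^j$ is diagonal, with entry $(-1)^{\lfloor2^{j+1}\omega/n\rfloor}$
at $\omega$. This sign records the $(j+1)$-st binary digit of $\omega/n$. The numbers
$\omega/n$ are at least $2^{-d}$ apart, so any two coordinates are distinguished by one of
$Z_0,\ldots,Z_{d-1}$. For $\eta\in\{0,1\}^d$, put
$$
Z_\eta=\prod_{j=0}^{d-1}Z_j^{\eta_j}
=Z^{\eta_0}D^{-1}Z^{\eta_1}D^{-1}\cdots D^{-1}Z^{\eta_{d-1}}D^{d-1}.
$$
The average of $Z_\eta TZ_\eta^{-1}$ over $\eta$ is then the diagonal part of $T$.

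Next, $D^jSD^{-j}=S^{2^j}$. If $0\le h<n$ has binary expansion $h=\sum_{j<d}h_j2^j$, then
$$
S^h=S^{h_0}DS^{h_1}D\cdots DS^{h_{d-1}}D^{-(d-1)}.
$$
Averaging the conjugates of a diagonal matrix by $S^h$ replaces each diagonal entry by the
mean of these entries. Thus, for independent uniform $h$ and $\eta$, the signed permutation
$W=S^hZ_\eta$ satisfies
$$
\E\,WTW^{-1}=\tau I.
$$
The displayed formulas write $W$ with at most $6d$ letters from $\{S,Z,D,D^{-1}\}$, hence with
at most $12d$ letters from $\{U_1,\ldots,U_5\}$. Lemma~\ref{lem:commute} and the convexity of
$\sigma$ give \eqref{eq:scalar}.
\end{proof}

\section{The trace estimate and large eigenspaces} \label{sec:trace}

\begin{lemma}[Trace estimate] \label{lem:trace}
Let $E\subset\R^n$ have dimension $k\ge1$, and let $w:\Z_n\to[0,\infty)$ satisfy
$\sum_\omega w(\omega)\le m$. There is $x\in E$ such that
$$
\norm x_q=1,
\quad
\sum_\omega w(\omega)x(\omega)^2\le\frac mk.
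$$
\end{lemma}

\begin{proof}
We may assume that the form $\sum_\omega w(\omega)x(\omega)^2$ is positive definite on $E$,
since otherwise a normalized null vector works. Let $\phi_1,\ldots,\phi_k$ be an orthonormal
basis of $E$ for this form, and put $\Phi=\sum_i\phi_i^2$. The trace of the identity on $E$ is
$$
k=\sum_\omega w(\omega)\Phi(\omega),
$$
so $\Phi(\omega_0)\ge k/m$ for some $\omega_0$. The vector $y=\sum_i\phi_i(\omega_0)\phi_i$
satisfies
$$
\sum_\omega w(\omega)y(\omega)^2=\Phi(\omega_0),
\quad
\norm y_q\ge y(\omega_0)=\Phi(\omega_0).
$$
Take $x=y/\norm y_q$.
\end{proof}

\begin{lemma}[Almost disjoint families] \label{lem:disjoint}
Let $0<\varepsilon<1$, and let $E\subset\R^n$ have dimension
\begin{align} \label{eq:dimension}
k\ge m^2n^{2/q}\varepsilon^{-q-2}.
\end{align}
There are $x_1,\ldots,x_m\in E$ with $\norm{x_i}_q=1$, and coordinate restrictions $y_i$ of
$x_i$, such that the family $(y_i)$ is disjoint and $\norm{x_i-y_i}_q\le2\varepsilon$ for all
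$i$.
\end{lemma}

\begin{proof}
We select the vectors greedily. Given $x_1,\ldots,x_{j-1}$, let $x_j$ be supplied by
Lemma~\ref{lem:trace} for the weight
$$
w_j(\omega)=\sum_{i<j}|x_i(\omega)|^q,
$$
whose total mass is $j-1\le m$. Put
$$
\theta=\varepsilon n^{-1/q},
\quad
\Omega_j=\{\omega:|x_j(\omega)|>\theta\}.
$$
The part of $x_j$ outside $\Omega_j$ has $\ell_q$-norm at most $\varepsilon$. For $i<j$,
Markov's inequality and \eqref{eq:dimension} give
$$
\norm{x_i\one_{\Omega_j}}_q^q\le\sum_{\omega\in\Omega_j}w_j(\omega)
\le\frac m{k\theta^2}\le\frac{\varepsilon^q}m.
$$
Hence the restriction of $x_i$ to $\bigcup_{j>i}\Omega_j$ also has $\ell_q$-norm at most
$\varepsilon$. Let $y_i$ be the restriction of $x_i$ to
$\Omega_i\setminus\bigcup_{j>i}\Omega_j$. These sets are pairwise disjoint, and
$\norm{x_i-y_i}_q\le2\varepsilon$.
\end{proof}

\begin{proposition}[Large eigenspaces] \label{prop:eigen}
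Let $T$ be an operator on $X(n,q,\lambda)$, and let $\mu\in\R$ satisfy
$$
\dim\ker(T-\mu I)\ge k_0,
\quad\text{where}\quad
k_0=\lambda^{(2M+2)q+4}\,n^{2/q}.
$$
Then
\begin{align} \label{eq:eigen}
\abs{\mu-\frac{\tr T}n}\le C_0\,\frac{\log n}\lambda\,\norm T.
\end{align}
\end{proposition}

\begin{proof}
Put $\tau=n^{-1}\tr T$ and $A=T-\tau I$. The number $|\tau|$ is at most the spectral radius of
$T$, hence at most $\norm T$. Together with \eqref{eq:equiv}, this yields
$$
\norm{A:\ell_q^n\to\ell_q^n}\le2\lambda\norm T.
$$
Apply Lemma~\ref{lem:disjoint} to $E=\ker(T-\mu I)$ with $\varepsilon=\lambda^{-2}$; the
right-hand side of \eqref{eq:dimension} is exactly $k_0$. We have
$1/2\le\norm{y_i}_q\le1$. Let $f_i\in B_p^n$ be the norming functional of $y_i$ in $\ell_q^n$.
It has the same support as $y_i$, so the family $(f_i)$ is disjoint and
$\langle x_i,f_i\rangle=\norm{y_i}_q$. Since $Ax_i=(\mu-\tau)x_i$,
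$$
\abs{\langle Ay_i,f_i\rangle-(\mu-\tau)\norm{y_i}_q}
=\abs{\langle A(y_i-x_i),f_i\rangle}\le\frac4\lambda\norm T.
$$
Averaging over $i$, we find
$$
\frac12|\mu-\tau|\le\sigma(A)+\frac4\lambda\norm T,
$$
and Proposition~\ref{prop:scalar} completes the proof.
\end{proof}

From now on, $n$ may have either parity.

\begin{proposition}[Spaces with few projections] \label{prop:space}
Let $n\ge3$ and let $2\le\lambda\le n$ be an integer. There is an $n$-dimensional normed space
on which every projection satisfies
\begin{align} \label{eq:space}
\rho(P)\ge\exp\left(C_1\sqrt{\log n\,\log\lambda}\right)
\quad\Longrightarrow\quad
\norm P\ge\frac\lambda{2C_0\log n}.
\end{align}
Here $C_1=6M+13$.
\end{proposition}

\begin{proof}
Set
$$
h=\sqrt{\log n\,\log\lambda},
\quad
q=\left\lceil\sqrt{\frac{\log n}{\log\lambda}}\right\rceil+1.
$$
Then $\log2\le\log\lambda\le h$, $q\log\lambda\le3h$ and $q^{-1}\log n\le h$. Let $n'$ be the
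largest odd integer not exceeding $n$, and let $X'=X(n',q,\lambda)$. The threshold $k_0$ of
Proposition~\ref{prop:eigen} for $X'$ satisfies
$$
k_0+1\le e^{(6M+12)h}+1\le e^{C_1h}.
$$
Our space is $X'$ if $n$ is odd, and $X'\oplus_q\R$ if $n$ is even. Let $Q$ be its natural
contractive projection onto $X'$.

Suppose that $\rho(P)\ge e^{C_1h}$, and put $T=QP|_{X'}$. Then $\norm T\le\norm P$. The
operator $T$ is the identity on $X'\cap\ker(I-P)$ and vanishes on $X'\cap\ker P$. Each of
these subspaces has dimension at least $\rho(P)-1\ge k_0$. Applying \eqref{eq:eigen} with
$\mu=1$ and with $\mu=0$, and adding, gives $1\le2C_0\lambda^{-1}(\log n)\norm P$.
\end{proof}

\section{Existence of projections and the proof of the theorem} \label{sec:existence}

We use three standard facts. Below, $g$ is a standard Gaussian vector in $\R^n$ and $|\cdot|$
is the Euclidean norm. First, every $n$-dimensional normed space, $n\ge2$, can be realized on
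$\R^n$ so that
\begin{align} \label{eq:position}
\E\norm g\cdot\E\norm g_*\le C_2\,n\log n,
\end{align}
where $\norm\cdot_*$ is the dual norm and $C_2\ge1$ \cite{FT,Pisier}. Second, let
$G:\R^k\to H$ be a standard Gaussian operator into a subspace $H\subset\R^n$ with
$\dim H\ge k$. For every norm on $\R^n$, the Chevet--Gordon inequality \cite{Gordon} and
Jensen's inequality give
\begin{align} \label{eq:chevet}
\E\max_{|x|=1}\norm{Gx}\le\E\norm g+\sqrt k\max_{y\in H,\,|y|=1}\norm y.
\end{align}
Third, the least singular value of $G$ satisfies \cite[Theorem II.13]{DS}
\begin{align} \label{eq:smin}
\p\left\{s_{\min}(G)\le\sqrt{\dim H}-\sqrt k-t\right\}\le e^{-t^2/2}
\quad(t>0).
\end{align}

The next lemma combines the selection arguments of Alon--Milman \cite{AM} and Talagrand
\cite{Talagrand} with the blocking argument of James \cite{James}, as in \cite{ST}. We include
a proof because we need the dependence on $\Lambda$.

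\begin{lemma}[Selection and blocking] \label{lem:blocking}
Let $z_1,\ldots,z_N$, $N\ge64$, be vectors of norm at least $1$ in a normed space $Y$. Let
$k,b,t$ be positive integers and $\Lambda\ge1$. Suppose that
$$
\E\Big\lVert\sum_{i=1}^Ng_iz_i\Big\rVert\le\sqrt k,
\quad
\Lambda^t\ge8\sqrt k,
\quad
b^t\le\frac{\sqrt N}2,
\quad
b\ge8\Lambda k,
$$
where the $g_i$ are independent standard Gaussians. Then $Y$ has a projection of rank $k$ and
norm at most $2\Lambda$.
\end{lemma}

\begin{proof}
For a finite family $(v_i)$, write
$$
\nu((v_i))=\max_{\pm}\Big\lVert\sum_i\pm v_i\Big\rVert
=\sup_{f\in B_{Y^*}}\sum_i|f(v_i)|.
$$
Put $\gamma=\sqrt{\pi k/2}$. The Gaussian hypothesis implies
$\E\norm{\sum\varepsilon_iz_i}\le\gamma$ for independent signs, and
$(\sum_if(z_i)^2)^{1/2}\le\gamma$ for $f\in B_{Y^*}$. In particular
$\nu((z_i))\le\gamma\sqrt N$.

Let $\delta_i\in\{0,1\}$ be independent with mean $N^{-1/2}$. Symmetrization and the
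contraction principle \cite[Section 4.2]{LeT}, applied to the maps $u\mapsto\delta_i|u|$, give
$$
\E\sup_{f\in B_{Y^*}}\sum_i\delta_i|f(z_i)|
\le\gamma+2\,\E\sup_{f\in B_{Y^*}}\sum_i\varepsilon_i\delta_i|f(z_i)|
\le\gamma+2\,\E\Big\lVert\sum_i\varepsilon_iz_i\Big\rVert<4\sqrt k.
$$
By Chebyshev's inequality, $\sum\delta_i\ge\sqrt N/2$ with probability at least $1/2$. Hence
some subfamily of $b^t$ vectors has $\nu\le8\sqrt k\le\Lambda^t$.

If $t\ge2$, split it into groups of size $b$. Either one group has $\nu\le\Lambda$, or each
group has a signed sum of norm greater than $\Lambda$. In the second case these sums, divided
by $\Lambda$, form a family of $b^{t-1}$ vectors of norm at least $1$ with
$\nu\le\Lambda^{t-1}$. By induction, we reach vectors $v_1,\ldots,v_b$ of norm at least $1$
with $\nu((v_i))\le\Lambda$.

Choose $f_i\in B_{Y^*}$ with $f_i(v_i)\ge1$. Select each index independently with probability
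$1/(4\Lambda)$, and retain a selected index $i$ if the sum of $|f_i(v_j)|$ over the selected
$j\ne i$ is at most $1/2$. That sum has mean at most $1/4$, so the expected number of retained
indices is at least $b/(8\Lambda)\ge k$. Thus there is a set $J$ of size $k$ such that
$$
\sum_{j\in J\setminus\{i\}}|f_i(v_j)|\le\frac12
\quad(i\in J).
$$
Define $V:\ell_\infty^J\to Y$ by $Ve_j=v_j$, and $F:Y\to\ell_\infty^J$ by
$Fy=(f_i(y))_{i\in J}$. Then $\norm V\le\Lambda$ and $\norm F\le1$, and diagonal dominance
gives $\norm{(FV)^{-1}}\le2$. The required projection is $V(FV)^{-1}F$.
\end{proof}

\begin{proposition}[Existence of projections] \label{prop:existence}
For all sufficiently large $n$ and $144\,C_2\log n\le L\le\sqrt n$,
\begin{align} \label{eq:existence}
K(n,L)\ge\exp\left(\tfrac1{100}\sqrt{\log n\,\log L}\right).
\end{align}
\end{proposition}

\begin{proof}
Assume first that $L\le n^{1/400}$, and put
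$$
h=\sqrt{\log n\,\log L},
\quad
k=\lceil e^{h/5}\rceil.
$$
Then $20\log L\le h\le(\log n)/20$, and $k\le n/100$ for large $n$. Let $Y$ be an
$n$-dimensional space, realized as in \eqref{eq:position}, and write $\ell=\E\norm g$ and
$\ell_*=\E\norm g_*$. We find a projection on $Y$ of rank $k$ and norm at most $L$.

Take a maximal orthonormal system of vectors with $\norm y>\ell/\sqrt k$, and a maximal
orthonormal system of vectors with $\norm y_*>\ell_*/\sqrt k$. Suppose that both have fewer
than $n/4$ elements, and let $H$ be the orthogonal complement of their union. Then
$\dim H\ge n/2$ and, by maximality,
$$
\norm y\le\frac\ell{\sqrt k}|y|,
\quad
\norm y_*\le\frac{\ell_*}{\sqrt k}|y|
\quad(y\in H).
$$
By \eqref{eq:chevet}, Markov's inequality and \eqref{eq:smin}, with probability at least
$1/3-e^{-n/200}>0$ a standard Gaussian operator $G:\R^k\to H$ satisfies
$$
\norm{G:\ell_2^k\to Y}\le6\ell,
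\quad
\norm{G:\ell_2^k\to Y^*}\le6\ell_*,
\quad
s_{\min}(G)\ge\frac{\sqrt n}2.
$$
The projection $G(G^*G)^{-1}G^*$ has rank $k$ and norm at most
$144\,\ell\ell_*/n\le L$ on $Y$.

Otherwise, one of the two systems has $N\ge n/4$ elements. Taking adjoints preserves the rank
and norm of a projection, so we may assume it is the first. Multiplying its elements by
$\sqrt k/\ell$ gives $z_1,\ldots,z_N$ with $\norm{z_i}\ge1$ and, by Jensen's inequality,
$\E\norm{\sum g_iz_i}\le\sqrt k$. Set
$$
\Lambda=\frac L2,
\quad
t=\left\lceil\frac{\log(8\sqrt k)}{\log\Lambda}\right\rceil,
\quad
b=\lfloor e^h\rfloor.
$$
For large $n$ we have $\log(8\sqrt k)\le h/8$ and $\log\Lambda\ge\frac12\log L$. Therefore
$$
t\le\frac h{4\log L}+1\le\frac h{3\log L},
\quad
b^t\le n^{1/3}\le\frac{\sqrt N}2,
\quad
\frac b{8\Lambda}\ge\frac{e^{19h/20}}8\ge k.
$$
Lemma~\ref{lem:blocking} supplies the projection. We have shown that $K(n,L)\ge e^{h/5}$ when
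$L\le n^{1/400}$. For larger $L$, monotonicity gives
$K(n,L)\ge K(n,n^{1/400})\ge n^{1/100}$, which also implies \eqref{eq:existence}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $1\le L\le\sqrt n$ and choose
$$
\lambda=\lfloor2C_0L\log n\rfloor+1.
$$
For large $n$ we have $2\le\lambda\le n$ and $\log\lambda\le2\log(L\log n)$. On the space of
Proposition~\ref{prop:space}, every projection with
$\rho(P)\ge\exp(C_1\sqrt{\log n\,\log\lambda})$ has norm greater than $L$. This proves
\eqref{eq:upper}. If $L\ge\log n$, then $\log(L\log n)\le2\log L$, and the upper bound in
\eqref{eq:main} follows. The lower bound is Proposition~\ref{prop:existence}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rank}]
Put
$$
u=\exp\left(\frac{\log^2k}{C_1^2\log n}\right).
$$
If the constant $C$ in the hypothesis is at least $2C_1$, then $(\log n)^4\le u\le n$. Apply
Proposition~\ref{prop:space} with $\lambda=\lfloor u\rfloor$. The rank threshold in
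\eqref{eq:space} is at most $k$, and the norm bound is at least $\sqrt u$ for large $n$. This
is the first assertion.

For the second, let $L=\exp(10^4\log^2k/\log n)$, so that $L\ge(\log n)^4$. If $L\le\sqrt n$,
Proposition~\ref{prop:existence} gives $K(n,L)\ge k$. If $L>\sqrt n$, the Kadec--Snobar
theorem provides a projection of norm at most $L$ onto any $k$-dimensional subspace.
\end{proof}

\end{document}
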